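\documentclass[11pt]{article}
\usepackage{amsmath,amssymb,amsthm}
\usepackage{hyperref}
\numberwithin{equation}{section}
\def\PP{\mathbb{P}}
\def\EE{\mathbb{E}}
\def\RR{\mathbb{R}}
\def\ii{\mathrm{i}}
\def\bx{\mathbf{x}}
\def\bX{\mathbf{X}}
\def\cA{\mathcal{A}}
\def\cC{\mathcal{C}}
\def\cE{\mathcal{E}}
\def\cS{\mathcal{S}}
\def\eps{\varepsilon}
\def\td{\tau_\partial}
\DeclareMathOperator{\osc}{osc}
\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\theoremstyle{remark}
\newtheorem{rem}{Remark}

\begin{document}

\title{Finite-time extinction of Fleming--Viot particle systems
for absorbed Brownian motion}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
The Fleming--Viot particle system is the standard approximation of the
conditional distributions of an absorbed Markov process. For Brownian motion
in an arbitrary bounded domain, it has been an open problem whether this
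system is defined for all times. We show that it need not be. In every
dimension $d\geq2$, we construct a bounded domain, with boundary smooth except
at one point, in which the system of $N$ particles almost surely makes
infinitely many jumps in finite time, for every $N\geq3$ and every initial
configuration. The restriction $N\geq3$ is optimal. In the same domain, the
conditional distributions converge to the quasi-stationary distribution
exponentially fast and uniformly in the initial law. The proof rests on a
ratchet effect: a periodic killing rate on the line can give a drift to a
system of three or more particles.
\end{abstract}

\section{Introduction}

This article concerns the particle approximation of the conditional
distributions of absorbed Brownian motion. Let $(B_t,t\geq0)$ be a Brownian
motion in a bounded domain $D\subset\RR^d$, absorbed at its first exit time
$\td$. The theory of quasi-stationarity~\cite{MV} describes the law of $B_t$
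given $t<\td$. In the most favourable situation, there are a probability
measure $\alpha$ on $D$ and constants $C,\gamma>0$ such that, for every
initial law $\mu$,
\begin{equation}\label{eq:unif}
\left\|\PP_\mu(B_t\in\cdot\mid t<\td)-\alpha\right\|_{TV}\leq Ce^{-\gamma t},
\quad\forall t\geq0.
\end{equation}
Then $\alpha$ is the unique quasi-stationary distribution. Champagnat and
Villemonais~\cite{CV} found a necessary and sufficient condition for this
property in the case of one-dimensional diffusions.

These laws are rarely explicit, and the conditioning event is exponentially
unlikely. They are therefore computed with the \emph{Fleming--Viot system} of
Burdzy, Ho{\l}yst, Ingerman and March~\cite{BHIM,BHM}. In this system, $N$
particles move as independent Brownian motions, and a particle which reaches
$\partial D$ jumps onto one of the others, chosen uniformly. This rule defines
the system up to the limit $\zeta$ of its successive jump times. One speaks of
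\emph{extinction} if $\zeta<\infty$.

Theorem~1.1 of~\cite{BHM} states that extinction never occurs, whatever the
domain. Its proof contains an error which could not be repaired,
see~\cite{BBF}, and the statement became an open problem. Our main result
(Theorem~\ref{thm:main}) is that it is false.
\begin{quote}
\emph{For every $d\geq2$, there is a bounded domain $D\subset\RR^d$
satisfying~\eqref{eq:unif} in which $\zeta<\infty$ almost surely, for every
$N\geq3$ and every initial configuration.}
\end{quote}

This has several consequences. First, the number of particles for which
non-extinction holds in all bounded domains is now known: it is $N=2$ only,
the positive result in that case being due to Kwa\'snicki~\cite{K}. Second,
the non-extinction hypothesis made in general approximation
theorems~\cite{V14,CDGR} is a real restriction, even for Brownian motion, and
it does not follow from~\eqref{eq:unif}. Third, the usual approximation of
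$\alpha$ by the equilibrium of the particle system can be unavailable for
every $N\geq3$, since in our domain there is no such equilibrium.

Our second result (Theorem~\ref{thm:ratchet}) identifies the mechanism.
Consider particles on the real line, with generator $d^2/dy^2$, killed at the
periodic rate $\delta(5+2\cos y-2\sin2y)$. The motion of one killed particle is
symmetric with respect to Lebesgue's measure. We show that the Fleming--Viot
system nevertheless has a drift, whose leading term as $\delta\to0$ is
\begin{equation}\label{eq:vN}
v_N\,\delta^4,\qquad v_N=\frac{9(N-2)}{10(N-1)^3}.
\end{equation}
The coefficient $v_N$ vanishes for $N=2$ and in the limit $N\to\infty$, and it
is positive in between. We arrange such a killing rate radially, with a period
that shrinks near the origin, so that the particles are carried to the origin
in finite time. We then imitate the killing rate by many small absorbing balls.

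\bigskip

Earlier results for Brownian motion all go in the direction of non-extinction.
It holds under regularity assumptions on the boundary~\cite{GK,V11}, and in
Lipschitz domains with a small Lipschitz constant~\cite{BBF}. The theorem
of~\cite{K} needs no regularity and covers symmetric processes with a finite
reference measure, but it relies on an invariance property specific to two
particles. Extinction was obtained in~\cite{BBP} for diffusions with a
singular drift pushing towards the boundary. To our knowledge, no example was
known for Brownian motion. Our construction does not decide the cases of
general Lipschitz domains and of simply connected planar domains.

Several of our tools are classical. That irreversibility and an asymmetric
periodic profile can produce transport is the principle of Brownian
motors~\cite{R}. We detect the drift with a corrector, as in periodic
homogenization~\cite{BLP}, and compute it with a form of the moment duality of
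population genetics~\cite{KN}. The replacement of a potential by small holes
goes back to~\cite{RT,CM}, among others; we prove the version that we need. The
proof of~\eqref{eq:unif} uses the box argument of~\cite{BB,A}.

Section~\ref{sec:reminders} recalls the construction of the particle system.
Section~\ref{sec:ratchet} treats periodic killing rates. In
Section~\ref{sec:results}, we state the main theorem
(Subsection~\ref{sec:main}), the estimate for a radial killing rate
(Subsection~\ref{sec:soft}) and the properties of the domain
(Subsection~\ref{sec:domain}). These results are proved in
Section~\ref{sec:proofs}.

\section{Some reminders on Fleming--Viot systems}\label{sec:reminders}

We use two kinds of absorption. A Brownian particle may die when it leaves an
open set $D$, or it may die at rate $V(B_t)$, where $V\geq0$ is locally
bounded. In both cases its lifetime has no atom in $(0,\infty)$, so two
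independent particles a.s.\ do not die simultaneously.

Fix $N\geq2$ and an initial configuration $\bx=(x_1,\dots,x_N)$. The particles
move independently until one of them dies. This particle is placed at the
position of one of the $N-1$ others, chosen uniformly, and the procedure starts
afresh from the new configuration. We obtain a right-continuous strong Markov
process $\bX_t=(X^1_t,\dots,X^N_t)$, $t<\zeta$, with law $\PP_\bx$. If the only
absorption is a bounded killing rate, then $\zeta=\infty$. Following a particle
backwards in time, and passing at each of its jumps to the particle on which it
landed, gives a continuous path, called its ancestral line.

The next lemma will be used to gather all the particles near one of them.

\begin{lem}\label{lem:gather}
For absorption outside $D$, for all $\bx\in D^N$, $T>0$ and measurable
$A\subset D$,
\[
\PP_\bx(T<\zeta,\ \bX_T\in A^N)\geq\PP_{x_1}(B_T\in A,\ T<\td)^N
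\prod_{j=2}^N\frac{\PP_{x_j}(\td\leq T)}{N-1}.
\]
\end{lem}

\begin{proof}
Let $M_s=\PP_{x_1}(B_T\in A,\,T<\td\mid\mathcal F_s)$, and assume $M_0>0$. We ask
that each particle $j\geq2$ dies at some time $s_j\leq T$ and chooses particle~1,
that there is no other death before $T$, and that all particles end in $A$.
The times $s_j$ and the choices are independent of the path of particle~1.
Given them, the remaining requirements have probability
$\EE_{x_1}[M_T\prod_jM_{s_j}]$. Under the probability measure
$Q=(M_T/M_0)\PP_{x_1}$ we have $\EE^Q[1/M_s]\leq1/M_0$. Two applications of
Jensen's inequality give
$\EE^Q[\prod_jM_{s_j}]\geq\exp(\sum_j\EE^Q\log M_{s_j})\geq M_0^{N-1}$.
\end{proof}

\section{Periodic killing rates on the line}\label{sec:ratchet}

Fix $N\geq3$ and set $p=1/(N-1)$. For $y\in\RR^N$, let $\bar y$ be the mean of
the coordinates and $\osc y=\max_jy_j-\min_jy_j$. Let $y^{j\to l}$ be the
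vector obtained by replacing $y_j$ with $y_l$, and
\[
J_jf(y)=p\sum_{l\neq j}\big(f(y^{j\to l})-f(y)\big).
\]
We use throughout the function
\[
w(y)=5+2\cos y-2\sin2y\in[1,9].
\]
The Fleming--Viot system on the line with killing rate $\delta w$ has generator
\[
\cA_\delta=\Delta+\delta\cS,\qquad\cS=\sum_{j=1}^Nw(y_j)J_j.
\]

\subsection{Drift of the particle system}

The following result says that the centre of mass, after a small correction,
has the drift~\eqref{eq:vN}.

\begin{thm}\label{thm:ratchet}
There are smooth functions $F_\delta:\RR^N\to\RR$, $0<\delta\leq1$, and a
constant $C$ depending only on $N$, such that
\begin{equation}\label{eq:drift}
|\cA_\delta F_\delta(y)-v_N\delta^4|\leq C\delta^5(1+\osc y),
\end{equation}
and such that $F_\delta(y)-\bar y$ and its derivatives of orders one and two
are bounded by $C\delta(1+\osc y)$.
\end{thm}

\begin{proof}
We perturb the function $e^{\ii\theta y_1}$, for $|\theta|<1/2$, and then
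differentiate at $\theta=0$.

\medskip\noindent\textit{Step 1: action on monomials.}\\
For a list $\xi=(\xi_1,\dots,\xi_n)$ of $n\leq N$ reals, let
$\langle\xi\rangle$ be the average of $\exp(\ii\sum_m\xi_my_{j_m})$ over all
choices of distinct indices $j_1,\dots,j_n$. The order of the entries is
irrelevant, and zero entries may be dropped. Write
$\cS=\sum_\kappa w_\kappa\cS_\kappa$, where
$\cS_\kappa=\sum_je^{\ii\kappa y_j}J_j$ and
\[
w_0=5,\qquad w_{\pm1}=1,\qquad w_{\pm2}=\pm\ii.
\]
When the particle carrying $\xi_m$ dies, it lands either on one of the $N-n$
particles carrying no entry, or on the particle carrying some $\xi_{m'}$. Hence
\begin{equation}\label{eq:rule}
\cS_\kappa\langle\xi\rangle=\sum_{m=1}^n\Big\{(1-(n-1)p)\langle\xi,\kappa\rangle
+p\sum_{m'\neq m}\langle\xi^{m,m'},\kappa\rangle
-\langle\xi+\kappa e_m\rangle\Big\}.
\end{equation}
Here $\xi^{m,m'}$ is the list in which $\xi_m$ and $\xi_{m'}$ are merged into
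their sum, $e_m$ is the $m$-th basis vector, and the first term is absent if
$n=N$. In particular,
\[
\cS_0=2p\,\cC,\qquad\text{where}\qquad
\cC\langle\xi\rangle=\sum_{m<m'}\big(\langle\xi^{m,m'}\rangle-\langle\xi\rangle\big).
\]

We only need the monomials
$[a\,|\,b_1,\dots,b_n]=\langle\theta+a,b_1,\dots,b_n\rangle$, where $a$ is an
integer and the $b_m$ are nonzero integers. They are linearly independent for
$\theta\neq0$. We call $[0\,|\,]=\langle\theta\rangle$ the \emph{trivial}
monomial. The first two cases of~\eqref{eq:rule} are
\begin{align*}
\cS_\kappa[a\,|\,]&=[a\,|\,\kappa]-[a+\kappa\,|\,],\\
\cS_\kappa[a\,|\,b]&=2(1-p)[a\,|\,b,\kappa]+2p[a+b\,|\,\kappa]
-[a+\kappa\,|\,b]-[a\,|\,b+\kappa].
\end{align*}
The operator $-(\Delta+\theta^2)$ multiplies $[a\,|\,b_1,\dots,b_n]$ by
$a^2+2\theta a+\sum_mb_m^2$, which is positive unless the monomial is trivial.
Let $R$ be the linear map which divides each nontrivial monomial by this
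number and sends the trivial one to $0$.

\medskip\noindent\textit{Step 2: construction of $F_\delta$.}\\
Set $\varphi_0=[0\,|\,]$ and $\varphi_n=R\cS\varphi_{n-1}$. Let $\ell_n(\theta)$
be the coefficient of the trivial monomial in $\cS\varphi_{n-1}$. All
coefficients are rational in $\theta$ and regular at $0$, and
\begin{equation}\label{eq:rec}
(\Delta+\theta^2)\varphi_n+\cS\varphi_{n-1}=\ell_n(\theta)\varphi_0,\qquad n\geq1.
\end{equation}
At $\theta=0$, we have $\varphi_0=1$, and $\varphi_n$ is a trigonometric
polynomial with mean zero for $n\geq1$. Since $\cS1=0$, an induction
based on~\eqref{eq:rec} shows that $\ell_n(0)=0$ and $\varphi_n|_{\theta=0}=0$
for $n\geq1$. Let $f_n=\operatorname{Im}\partial_\theta\varphi_n|_{\theta=0}$.
Then $f_0=\bar y$ and $\Delta f_n+\cS f_{n-1}=\operatorname{Im}\ell_n'(0)$.
Therefore $F_\delta=\sum_{n=0}^4\delta^nf_n$ satisfies
\[
\cA_\delta F_\delta=\sum_{n=1}^4\delta^n\operatorname{Im}\ell_n'(0)+\delta^5\cS f_4.
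\]

For $n\geq1$, $f_n$ is a finite sum of products of an affine function and a
trigonometric polynomial. The translation by $2\pi(1,\dots,1)$ multiplies
$\varphi_n$ by $e^{2\pi\ii\theta}$. As $\varphi_n$ vanishes at $\theta=0$, this
translation leaves $f_n$ invariant. Hence $f_n$, its first two derivatives and
$\cS f_n$ are bounded by $C(1+\osc y)$. It remains to show that
$\ell_n'(0)=0$ for $n\leq3$ and that $\operatorname{Im}\ell_4'(0)=v_N$.

\medskip\noindent\textit{Step 3: reduction by symmetry.}\\
We have $\ell_n(\theta)=\sum_Mc_M(\theta)\prod_{\kappa\in M}w_\kappa$. The sum is
over multisets $M$ of $n$ elements of $\{0,\pm1,\pm2\}$ with sum zero, and $c_M$
is the sum, over the distinct orderings $(\kappa_1,\dots,\kappa_n)$ of $M$, of
the coefficient of the trivial monomial in
$\cS_{\kappa_n}R\cdots R\cS_{\kappa_1}[0\,|\,]$. The function $c_M$ is real.
Changing the sign of all entries shows that $c_{-M}(\theta)=c_M(-\theta)$, so
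$c_M'(0)=0$ whenever $M=-M$. For $n\leq4$, the only other multisets are
$\pm M_3$ and $\pm M_4$, with $M_3=\{1,1,-2\}$ and $M_4=\{0,1,1,-2\}$. Thus
\begin{equation}\label{eq:reduction}
\ell_1'(0)=\ell_2'(0)=0,\qquad\ell_3'(0)=-2\ii\,c_{M_3}'(0),\qquad
\ell_4'(0)=-10\ii\,c_{M_4}'(0).
\end{equation}

\noindent\textit{Step 4: the two remaining coefficients.}\\
Let $(\eta,\kappa,\rho)$ be one of the three orderings of $M_3$, so that
$\eta+\kappa=-\rho$, and let $s=\eta^2+\kappa^2$. Step~1 gives
\begin{align*}
\psi_1&:=R\cS_\eta[0\,|\,]=\frac{[0\,|\,\eta]}{\eta^2}
-\frac{[\eta\,|\,]}{\eta^2+2\theta\eta},\\
\psi_2&:=R\cS_\kappa\psi_1=u_1[0\,|\,\eta,\kappa]+u_2[\eta\,|\,\kappa]
+u_3[\kappa\,|\,\eta]+u_4[0\,|\,{-\rho}]+u_5[-\rho\,|\,],
\end{align*}
where
\begin{gather*}
u_1=\frac{2(1-p)}{s\eta^2},\qquad
u_2=\frac1{s+2\theta\eta}\Big(\frac{2p}{\eta^2}-\frac1{\eta^2+2\theta\eta}\Big),
\qquad u_3=\frac{-1}{\eta^2(s+2\theta\kappa)},\\
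u_4=\frac{-1}{\eta^2\rho^2},\qquad
u_5=\frac1{(\eta^2+2\theta\eta)(\rho^2-2\theta\rho)}.
\end{gather*}
Denoting derivatives at $\theta=0$ by primes, we have $u_1'=u_4'=0$ and
\[
U:=u_2'+u_3'=\frac2{s\eta^3}+\frac{2(1-2p)}{s^2\eta}+\frac{2\kappa}{s^2\eta^2},
\qquad u_5'=\frac2{\eta^2\rho^3}-\frac2{\eta^3\rho^2}.
\]
The only monomials whose image by $\cS_\rho$ contains the trivial one are
$[0\,|\,{-\rho}]$ and $[-\rho\,|\,]$, both with coefficient $-1$. So the ordering
contributes $-(u_4+u_5)$ to $c_{M_3}$. As $u_5'$ is antisymmetric in
$(\eta,\rho)$, we get $c_{M_3}'(0)=0$.

The orderings of $M_4$ are obtained by inserting $\cS_0=2p\,\cC$ in one of four
positions. The first position contributes nothing, because $\cC[0\,|\,]=0$. Let
$2pK_2$, $2pK_3$ and $2pK_4$ be the contributions of the others. Since
$R\cC\psi_1=-\eta^{-2}\psi_1$,
\[
K_2=\frac{u_4+u_5}{\eta^2}.
\]
In $\cC\psi_2$, the coefficients of $[0\,|\,{-\rho}]$ and $[-\rho\,|\,]$ are
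$u_1-u_4$ and $u_2+u_3+u_4$. Hence
\[
K_3=-\frac{u_1-u_4}{\rho^2}-\frac{u_2+u_3+u_4}{\rho^2-2\theta\rho}.
\]
Finally, the only monomials whose image by $\cC$ contains the trivial one are
$[b\,|\,{-b}]$ and $[0\,|\,b,-b]$, both with coefficient $1$. The map $R$
multiplies them by $g_b=(2b^2+2\theta b)^{-1}$ and $h_b=(2b^2)^{-1}$
respectively. Collecting these monomials in $\cS_\rho\psi_2$
with~\eqref{eq:rule}, we find
\begin{align*}
K_4={}&u_1(2ph_\rho-h_\eta-h_\kappa)+u_2(2pg_{-\rho}-g_\eta-g_{-\kappa})
+u_3(2pg_{-\rho}-g_{-\eta}-g_\kappa)\\
&+u_4\big(2(1-p)h_\rho+2pg_{-\rho}-g_\rho\big)+u_5g_{-\rho}.
\end{align*}
Using $g_b'=-1/(2b^3)$, we obtain
\begin{align*}
K_2'&=\frac2{\eta^4\rho^3}-\frac2{\eta^5\rho^2},\qquad\qquad
K_3'=\frac{4(1-p)}{s\eta^2\rho^3}+\frac2{\eta^2\rho^5}-\frac U{\rho^2},\\
K_4'&=U\Big(\frac p{\rho^2}-\frac1{2\eta^2}-\frac1{2\kappa^2}\Big)
-\frac{2p(1-p)}{s\eta^2\rho^3}
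+\frac p{s\eta^2}\Big(\frac1{\eta^3}-\frac1{\kappa^3}\Big)
+\frac{1-p}{\eta^2\rho^5}-\frac1{\eta^3\rho^4}.
\end{align*}
The three orderings give the following values.
\[
\begin{array}{c|c|c|r}
(\eta,\kappa,\rho)&s&U&800\,(K_2'+K_3'+K_4')\\ \hline
(1,1,-2)&2&2-p&-2925+1725p-300p^2\\
(1,-2,1)&5&(8-4p)/25&1824-1116p+192p^2\\
(-2,1,1)&5&(8p-7)/100&1101-645p+144p^2
\end{array}
\]
The last column sums to $-36p(1-p)$. Hence $c_{M_4}'(0)=-\frac9{100}p^2(1-p)$,
and~\eqref{eq:reduction} gives
$\operatorname{Im}\ell_4'(0)=\frac9{10}p^2(1-p)=v_N$.
\end{proof}

\begin{rem}
The result vanishes at $p=1$, that is, for two particles. This is a check on
the computation, since a nonzero drift for $N=2$ would lead to a contradiction
with~\cite{K} through the construction below.
\end{rem}

\section{Extinction for absorbed Brownian motion}\label{sec:results}

\subsection{A domain where every system with $N\geq3$ becomes extinct}
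\label{sec:main}

\begin{thm}\label{thm:main}
Let $d\geq2$. There is a domain $D\subset\RR^d$, obtained from an open ball by
removing its centre and a sequence of disjoint closed balls which accumulate
only at the centre, with the following two properties.
\begin{description}
\item[\textmd{(i)}] For every $N\geq3$, there are $C,c>0$ such that the
Fleming--Viot system of $N$ Brownian particles in $D$ satisfies
\[
\PP_\bx(\zeta>t)\leq Ce^{-ct},\qquad\forall\bx\in D^N,\ \forall t\geq0.
\]
In particular, $\zeta<\infty$ almost surely.
\item[\textmd{(ii)}] Brownian motion absorbed outside $D$
satisfies~\eqref{eq:unif}.
\end{description}
\end{thm}

The next two subsections describe the domain and the estimates on which the
proof is based.

\subsection{A radial killing rate}\label{sec:soft}

On $\RR^d\setminus\{0\}$, define
\[
V(x)=\tfrac12|x|^{-79/20}\,w(1/|x|).
\]
To a configuration $\bx$ we associate the vector $y\in\RR^N$ with
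$y_j=1/|x_j|$. We call $\bar y$ the \emph{depth} of $\bx$, and we say that
$\bx$ is \emph{tight} if $\osc y\leq\bar y^{\,3/80}$.

For a system started from a tight configuration of depth $Y$, let $y(t)$ be the
vector associated with $\bX_t$. Let $\cE$ be the event that $\zeta>Y^{-3}$,
that all the $y_j(t)$, $t\leq Y^{-3}$, lie in a compact subset of $(Y/2,2Y)$,
and that
\[
\bar y(Y^{-3})>Y+Y^{3/4},\qquad\osc y(Y^{-3})<Y^{3/80}.
\]
On $\cE$, the configuration at time $Y^{-3}$ is again tight, and it is deeper.

\begin{prop}\label{prop:soft}
Let $d\geq1$ and $N\geq3$. There is $Y_N$ such that the system with killing
rate $V$ satisfies $\PP_\bx(\cE)\geq1-Y^{-1/2}$ for every tight $\bx$ of depth
$Y\geq Y_N$.
\end{prop}

\begin{rem}
Iterating this estimate as in Step~1 of Subsection~\ref{sec:proof-i} shows that
the system with killing rate $V$ becomes extinct with positive probability. In
particular, this happens for a one-dimensional Brownian motion with a smooth
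killing rate on $(0,\infty)$.
\end{rem}

\subsection{Construction of the domain}\label{sec:domain}

From now on $d\geq2$. Define the \emph{shells}
\[
S_0=\{|x|_\infty\geq1,\ |x|<4d\},\qquad
S_k=\{2^{-k}\leq|x|_\infty\leq2^{1-k}\},\quad k\geq1.
\]
A \emph{mesh} is a sequence $(\eps_k)_{k\geq1}$ of powers of $2$ with
$\eps_k\leq2^{-k}$. We tile $S_k$ by dyadic cubes of side $\eps_k$. Let
$\omega$ be the volume of a ball of diameter $1$. In a cube with centre $z$ and
side $\eps$, set
\[
\chi(x)=\frac{2V(z)}{d\,\omega}\int_{|x-z|}^{\eps/2}
\big((\eps/2)^dr^{1-d}-r\big)\,dr\quad\text{if }|x-z|\leq\eps/2,
\]
and $\chi(x)=0$ in the rest of the cube. This function is $C^1$ away from $z$,
it tends to $+\infty$ at $z$, and $\frac12\Delta\chi=V(z)/\omega$ for
$0<|x-z|<\eps/2$. The \emph{hole} of the cube is the closed ball
$\{\chi\geq1\}$. Since $|\nabla\chi|\leq CV(z)\eps^d|x-z|^{1-d}$, we have
\begin{equation}\label{eq:chi}
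\chi(x)\leq CV(z)\eps\quad\text{if }|x-z|\geq\eps^{1+1/d},\qquad
\int_{\mathrm{cube}}|\nabla\chi|\leq CV(z)\eps^{d+1}.
\end{equation}
We always take each $\eps_k$ so small that $\eps_k^{1/d}<1/2$ and that each hole
of $S_k$ has radius less than $\eps_k^{1+1/d}$. The domain is
\[
D=\{0<|x|<4d\}\setminus\bigcup\text{holes}.
\]

The open ball $\{|x-z|<\eps^{1+1/d}\}$ of a cube is called a \emph{collar}, and
so is the set $\{|x|>4d-1\}$. A point of $D$ is \emph{free} if it lies in no
collar, and a configuration is free if all its points are. The free points of a
shell form a compact subset of $D$, which contains the interfaces with the
neighbouring shells.

The next lemma says that fine holes act as the killing rate $V$.

\begin{lem}\label{lem:homog}
Let $\Sigma$ be a finite union of shells $S_k$, $k\geq1$, and consider a
sequence of meshes, indexed by $n$, which tend to $0$ in $\Sigma$. Keep only the
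holes and collars of $\Sigma$, and let $\tau_n$ be the hitting time of these
holes by Brownian motion in $\RR^d$.
\begin{description}
\item[\textmd{(a)}] If $x_n\to x$ and each $x_n$ is free, then $(B,\tau_n)$ under
$\PP_{x_n}$ converges in law to $(B,\tau)$ under $\PP_x$, where
$\tau\in(0,\infty]$ is the lifetime for the killing rate $V\mathbf 1_\Sigma$.
\item[\textmd{(b)}] If $\bx_n\to\bx$ and each $\bx_n$ is free, then the system
absorbed at the holes and started from $\bx_n$ converges in law to the system
with killing rate $V\mathbf 1_\Sigma$ started from $\bx$. More precisely,
$\PP_{\bx_n}(\zeta\leq t)\to0$ for all $t$, and the convergence holds for the
Skorokhod topology. Moreover, if $t_n\to t>0$, then $\bX_{t_n}$ is free with
probability tending to $1$.
\end{description}
\end{lem}

Let $T_k=2^{-79k/20}$, so that $V$ is comparable to $1/T_k$ on $S_k$. For
$x\in S_k$, let $A_{x,k}$ be the set of free points $x'$ such that
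$|x'-x|<2\sqrt{T_k}$ and $|x'|>|x|+\sqrt{T_k}$.

\begin{prop}\label{prop:mesh}
There are a mesh, an integer $k_0\geq1$ and a constant $c_0>0$ such that, for
absorption outside $D$, the following hold.
\begin{description}
\item[\textmd{(P1)}] $\PP_x(\td\leq T_k)\geq c_0$ for all $k\geq k_0$ and all
$x\in S_k\cap D$.
\item[\textmd{(P2)}] $\PP_x(T_k<\td,\ B_{T_k}\in A_{x,k})\geq c_0$ for all
$k\geq k_0$ and all free $x\in S_k$.
\item[\textmd{(P3)}] For every $N\geq3$ there is $Y_N'$ such that, for all free
and tight $\bx$ of depth $Y\geq Y_N'$,
\[
\PP_\bx(\cE,\ \bX_{Y^{-3}}\text{ is free})\geq1-2Y^{-1/2}.
\]
\end{description}
\end{prop}

We shall prove Theorem~\ref{thm:main} for any such mesh.

\section{Proof of the results of Section~\ref{sec:results}}\label{sec:proofs}

Below, $C$ and $c$ are positive constants whose values may vary. They depend
on $d$ and, when a particle system is involved, on $N$.

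\subsection{Proof of Proposition~\ref{prop:soft}}

In the variable $y=1/|x|$, the radial part of the Laplacian is
$y^4(\partial_y^2+\frac{3-d}y\partial_y)$. Set $\delta=Y^{-1/20}$, and use the
time $u=Y^4t/2$, so that $t=Y^{-3}$ becomes $u=Y/2$. In this time, $y$ is a
Markov process with generator
\[
\widetilde\cA=\sum_j\Big(\frac{y_j}Y\Big)^4
\Big(\partial_j^2+\frac{3-d}{y_j}\partial_j\Big)
+\delta\sum_j\Big(\frac{y_j}Y\Big)^{79/20}w(y_j)J_j.
\]
Initially $\bar y=Y$ and $\osc y\leq\delta^{-3/4}$. Let $\sigma$ be the first time
at which some $y_j$ leaves $(Y/2,2Y)$. We assume throughout that $Y$ is large.

\medskip\noindent\textit{Step 1: the particles stay together.}\\
We claim that, with probability at least $1-1/Y$, for all
$u\leq\sigma\wedge(Y/2)$,
\begin{equation}\label{eq:osc}
\osc y(u)\leq2\delta^{-3/4},\qquad\text{and}\qquad
\osc y(u)\leq\delta^{-2/3}\ \text{ if }u\geq h:=\delta^{-1}\log^2Y.
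\end{equation}
Before $\sigma$, each death rate lies in $[c_1\delta,c_2\delta]$, with $c_1=1/16$
and $c_2=144$. We may thus generate the jumps of $j$ onto $l$ by thinning a
Poisson process $\Pi_{jl}$ of rate $pc_2\delta$ with uniform marks in $[0,1]$,
these processes being independent. Points with mark below $c_1/c_2$ are always
accepted. Let $Z^j$ be the process $y_j$ with its jumps removed, stopped at
$\sigma$. Its quadratic variation grows at rate at most $C$, and its drift is at
most $C/Y$ in absolute value.

For an integer $0\leq m\leq Y$, let $I_m=[mh,(m+1)h]$ and consider three events.
\begin{itemize}
\item Each $Z^j$ oscillates by at most $\delta^{-1/2}\log^2Y$ on $I_m$.
\item The $\Pi_{jl}$ have in total at most $\log^3Y$ points in $I_m$.
\item On some subinterval of $I_m$ of length $1/\delta$, the only points are one
point of $\Pi_{j1}$ for each $j\geq2$, with mark below $c_1/c_2$.
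\end{itemize}
Each event fails with probability at most $Ce^{-c\log^2Y}$. For the first, this
is the exponential martingale inequality. For the second, it is a Poisson tail
bound. For the third, $I_m$ contains $\lfloor\log^2Y\rfloor$ disjoint
subintervals, which succeed independently with a probability not depending on
$Y$. Hence all these events occur, for all $m$, with probability at least
$1-1/Y$.

In that case, before $\sigma$, an ancestral line moves by at most
\[
(2\log^3Y+2)\,\delta^{-1/2}\log^2Y\leq\tfrac12\delta^{-2/3}
\]
during two consecutive intervals $I_m$, $I_{m+1}$. This gives~\eqref{eq:osc} for
$u\leq h$. If $u\geq h$, let $I_m$ be the last interval contained in $[0,u]$. By
the third event, all ancestral lines from time $u$ coincide at time $mh$, and
\eqref{eq:osc} follows.

\medskip\noindent\textit{Step 2: the particles move inwards.}\\
Let $\sigma'$ be the first time at which $\osc y\geq3\delta^{-3/4}$ or
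$|\bar y-Y|\geq v_N\delta^4Y$. Up to $\sigma'$, we have $y_j/Y=1+O(\delta^4)$ for
all $j$, so $\sigma'\leq\sigma$. Also $\osc y\leq3\delta^{-3/4}$ up to and
including $\sigma'$, because jumps do not increase $\osc y$. In this region, the
function $F=F_\delta$ of Theorem~\ref{thm:ratchet} satisfies
\[
|F-\bar y|\leq C,\qquad|\partial_jF|\leq C,\qquad
|\partial_j^2F|\leq C\delta^{1/4},\qquad
|F(y^{j\to l})-F(y)|\leq C\delta^{-3/4}.
\]
It follows that
$|\widetilde\cA F-\cA_\delta F|\leq C(\delta^{17/4}+1/Y)$. By~\eqref{eq:drift},
we get $\widetilde\cA F=v_N\delta^4+O(\delta^{17/4})$. Therefore, for
$u\leq\sigma'\wedge(Y/2)$,
\[
\bar y(u)=Y+v_N\delta^4u+O(1+\delta^{17/4}Y)+M_u,
\]
where $M$ is a martingale whose predictable bracket grows at rate at most
$C(1+\delta\cdot\delta^{-3/2})\leq CY^{1/40}$. By Doob's inequality,
\[
\PP\Big(\sup_{u\leq\sigma'\wedge(Y/2)}|M_u|>Y^{31/40}\Big)
\leq CY^{1+1/40-31/20}=CY^{-21/40}.
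\]
Note that $\delta^4Y=Y^{4/5}$. Hence, with probability at least $1-Y^{-1/2}$,
both~\eqref{eq:osc} and
\[
\bar y(u)=Y+v_N\delta^4u+o(Y^{4/5}),\qquad u\leq\sigma'\wedge(Y/2),
\]
hold, with a deterministic bound on the error. These two estimates force
$\sigma'>Y/2$. At time $u=Y/2$ they give
$\bar y=Y+(v_N/2+o(1))Y^{4/5}>Y+Y^{3/4}$ and
$\osc y\leq\delta^{-2/3}<Y^{3/80}$. So $\cE$ occurs.\qed

\subsection{Proof of Lemma~\ref{lem:homog}}

Let $\chi_n$ be equal to $\chi\wedge1$ on $\Sigma$ and to $0$ elsewhere. Let $V_n$
be equal to $V(z)/\omega$ on the ball inscribed in each cube of $\Sigma$, and to
$0$ elsewhere. The functions $V_n$ are uniformly bounded and converge weakly to
$V\mathbf 1_\Sigma$. Outside the holes, $\chi_n$ is $C^1$ with bounded second
derivatives and $\frac12\Delta\chi_n=V_n$ a.e., so It\^o's formula applies up to
$\tau_n$. The total volume of the collars tends to $0$, and hence
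\begin{equation}\label{eq:free}
\sup_{x\in\RR^d,\ s\geq s_0}\PP_x(B_s\text{ is in a collar})\to0,
\qquad\forall s_0>0.
\end{equation}
By~\eqref{eq:chi}, $\chi_n\to0$ uniformly on free points, and $\chi_n$ and
$\nabla\chi_n$ tend to $0$ in $L^1$. In this proof, constants may also depend
on $\Sigma$, on the time horizon and on the test function.

\medskip\noindent\textit{Step 1: one particle at a fixed time.}\\
Let $H^n_t=\int_0^tV_n(B_s)\,ds$ and $M^n_t=\mathbf 1_{t<\tau_n}e^{H_t^n}$. By
It\^o's formula,
\begin{equation}\label{eq:early}
\PP_{x_n}(\tau_n\leq s)\leq\EE_{x_n}\chi_n(B_{s\wedge\tau_n})\leq\chi_n(x_n)+Cs.
\end{equation}
Let $f$ be smooth and bounded with bounded derivatives, and let
$u(s,x)=\EE_xf(B_{t-s})$. Consider the bounded process
\[
G_s=u(s,B_s)(1-\chi_n(B_s))e^{H_s^n},\qquad s\leq t,
\]
stopped at $\tau_n$, where it vanishes. Its drift before $\tau_n$ is
\[
-e^{H_s^n}\big(uV_n\chi_n+\nabla u\cdot\nabla\chi_n\big)(s,B_s).
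\]
Fix $s_0\in(0,t)$. Since $B_s$ has a bounded density for $s\geq s_0$, we have
$\EE G_t-\EE G_{s_0}\to0$ and $\EE G_t-\EE[f(B_t)M_t^n]\to0$.
By~\eqref{eq:early}, $\limsup_n|\EE G_{s_0}-u(0,x)|\leq C\sqrt{s_0}$. Letting
$s_0\to0$, we obtain
\begin{equation}\label{eq:onetime}
\EE_{x_n}[f(B_t)M_t^n]\to\EE_xf(B_t).
\end{equation}

\noindent\textit{Step 2: proof of \textup{(a)}.}\\
The convergence~\eqref{eq:onetime} holds along every convergent sequence of
free points, and $M^n_t\leq C$. By~\eqref{eq:free} and the Markov property, it
extends by induction to products $\prod_mf_m(B_{t_m})$ in place of $f(B_t)$.
The measures $M_t^n\PP_{x_n}$ are tight, so they converge weakly to $\PP_x$.

Next, let $H_t=\int_0^t(V\mathbf 1_\Sigma)(B_s)\,ds$ and
$W_n=V_n-V\mathbf 1_\Sigma$. For $r>0$, the functions $x\mapsto\EE_xW_n(B_r)$ are
uniformly bounded and tend to $0$ pointwise. Expanding the square and using the
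Markov property, we get $\EE_{x_n}(H^n_t-H_t)^2\to0$. The functional $H_t$ is
a.s.\ continuous under $\PP_x$, because $\partial\Sigma$ has zero volume. Thus,
for every bounded continuous functional $\Phi$,
\[
\EE_{x_n}[\Phi(B)\mathbf 1_{t<\tau_n}]=\EE_{x_n}[\Phi(B)e^{-H_t^n}M_t^n]
\to\EE_x[\Phi(B)e^{-H_t}].
\]
This proves (a).

\medskip\noindent\textit{Step 3: proof of \textup{(b)}.}\\
Fix a finite time horizon. Until the first jump, the system consists of
independent pairs $(B^j,\tau_n^j)$, which converge in law by (a). The limiting
lifetimes are positive, and those which are finite are distinct. Hence the path
up to the first jump, the time of this jump, the two labels involved and the
new configuration converge jointly in law. For $l\neq j$, the time $\tau_n^j$ is
independent of $B^l$. By~\eqref{eq:free} and~\eqref{eq:early}, the probability
that the jump occurs within the horizon and leads to a configuration which is
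not free tends to $0$.

We may therefore apply the same argument after the first jump, by the strong
Markov property. By induction, the system converges in law up to its $m$-th
jump, jointly with the jump times, for every $m$. The limiting system has a
bounded killing rate, so it has finitely many jumps within the horizon. This
gives the asserted convergence. Finally,
$\limsup_n\PP_{\bx_n}(\text{a jump occurs in }[t_n-s_0,t_n])\leq Cs_0$. In the
absence of such a jump, $\bX_{t_n}$ is obtained from $\bX_{t_n-s_0}$ by Brownian
increments, and~\eqref{eq:free} applies. Letting $s_0\to0$ ends the proof.\qed

\subsection{Proof of Proposition~\ref{prop:mesh}}

Fix $k\geq k_0$, where $k_0$ is large and depends only on $d$. Restrict (P1) and
(P2) to $x\in S_k$. Restrict (P3) to depths $Y\in[2^k,2^{k+1}]$ and to the
finitely many $N$ with $3\leq N\leq k$ and $Y_N\leq2^k$. Let $\Sigma$ be the
union of the $S_j$ with $|j-k|\leq j_0$, where $j_0$ is large and depends only
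on $d$. We claim that the restricted statements hold as soon as the mesh is
small enough in $\Sigma$. Each $\eps_j$ is then subject to finitely many upper
bounds, so the claim proves the proposition.

For (P3), the event $\cE$ only involves the system while it stays in the
interior of $\Sigma$. If the claim failed, there would be meshes tending to $0$
in $\Sigma$, and free tight configurations $\bx_n$ violating (P3) for one fixed
$N$. By compactness we may assume that $\bx_n\to\bx$, with $\bx$ tight. The event
$\cE$ is defined by strict inequalities, and the limiting system a.s.\ does not
jump at a fixed time. Lemma~\ref{lem:homog}(b) and Proposition~\ref{prop:soft}
then show that the probability in (P3) has lower limit at least $1-Y^{-1/2}$,
where $Y$ is the depth of $\bx$. This is a contradiction.

For (P2), note that $VT_k$ lies between two positive constants, depending only
on $d$, within distance $3\sqrt{T_k}$ of $S_k$. Consider the event that the
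particle survives up to $T_k$, stays within distance $3\sqrt{T_k}$ of $x$, and
satisfies $|B_{T_k}-x|<2\sqrt{T_k}$ and $|B_{T_k}|>|x|+\sqrt{T_k}$. By Brownian
scaling, its probability for the killing rate $V$ is bounded below uniformly in
$k$ and $x\in S_k$. The same compactness argument, with
Lemma~\ref{lem:homog}(a) and~\eqref{eq:free}, gives (P2).

In the same way, for a fine enough mesh, Brownian motion started from a free
point within distance $\sqrt{T_k}$ of $S_k$ hits a hole before time $T_k/2$ with
probability at least $c$. By~\eqref{eq:free}, an unstopped Brownian motion
started anywhere in $S_k$ is at such a free point at time $T_k/2$ with
probability at least $c$. This gives (P1).\qed

\subsection{Proof of Theorem~\ref{thm:main}(i)}\label{sec:proof-i}

Fix $N\geq3$. We show that the probability of extinction within a fixed time is
bounded below, for larger and larger classes of initial configurations.

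\medskip\noindent\textit{Step 1: free and tight configurations.}\\
Start from a free and tight configuration of depth $Y^{(0)}\geq Y_N'$. Apply
(P3) repeatedly, using the strong Markov property, and let $Y^{(n)}$ be the
depth after $n$ successful stages. Since $(Y+Y^{3/4})^{1/4}\geq Y^{1/4}+1/8$ for
$Y\geq1$, we have $(Y^{(n)})^{1/4}\geq(Y^{(0)})^{1/4}+n/8$. The probability that
some stage fails is thus at most
\[
2\sum_{n\geq0}\big((Y^{(0)})^{1/4}+n/8\big)^{-2}\leq18\,(Y^{(0)})^{-1/4}.
\]
Choose $Y_N''\geq Y_N'$ so that this bound is at most $1/2$ for
$Y^{(0)}\geq Y_N''$. If all stages succeed, their total duration is
$t_\infty=\sum_n(Y^{(n)})^{-3}\leq1$, and all particles tend to the origin as
$t\uparrow t_\infty$. Independent Brownian motions a.s.\ never reach the origin
simultaneously, so infinitely many jumps occur before $t_\infty$. Hence
$\PP_\bx(\zeta\leq1)\geq1/2$ for all free and tight $\bx$ of depth at least
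$Y_N''$.

\medskip\noindent\textit{Step 2: good configurations.}\\
Call $\bx$ \emph{good} if, for some $k\geq0$, all its points lie in
$\bigcup_{j\geq k}S_j$ and one of them is a free point of $S_k$. We may assume
that this point is $x_1$. We claim that
\begin{equation}\label{eq:good}
\inf_{\bx\text{ good}}\PP_\bx(\zeta\leq2)>0.
\end{equation}
Every configuration in $(A_{x_1,k})^N$ is free, has depth comparable to $2^k$,
and satisfies $\osc y\leq C4^k\sqrt{T_k}=C2^{k/40}$. So there is
$k_1\geq k_0$ such that, for $k\geq k_1$, all these configurations are tight
and have depth at least $Y_N''$. By Lemma~\ref{lem:gather}, (P1) and (P2), the
system is in $(A_{x_1,k})^N$ at time $T_k$ with probability at least
$c_0^N(c_0/(N-1))^{N-1}$. Step~1 then applies.

If $k<k_1$, then $x_1$ belongs to a fixed compact subset of $D$. Take a small
open ball $A$ of free points such that all configurations in $A^N$ are tight
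and have depth at least $Y_N''$. Since $D$ is connected,
$\PP_{x_1}(B_1\in A,\,1<\td)\geq c$. Since $D$ is bounded,
$\inf_{x\in D}\PP_x(\td\leq1)>0$. Lemma~\ref{lem:gather} with $T=1$ and Step~1
complete the proof of~\eqref{eq:good}.

\medskip\noindent\textit{Step 3: arbitrary configurations.}\\
For $x$ in a collar, let $q(x)$ be its squared distance to the corresponding
hole, or to the sphere $\{|x|=4d\}$ for the outer collar. A direct computation
gives
\begin{equation}\label{eq:q}
\tfrac12\Delta q\geq\tfrac12\quad\text{and}\quad0\leq q\leq\eps_k^2
\qquad\text{in the collars of }S_k\cap D,
\end{equation}
where $\eps_0=1$. The set of good configurations is closed in $D^N$. Let
$\sigma$ be its hitting time, and let $k(t)$ be the smallest index of a shell
occupied at time $t$.

Consider a period before $\sigma\wedge\zeta$ during which $k(t)=k$. All particles
of $S_k$ are then in collars. No particle can enter or leave $S_k$
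continuously, since the interfaces are free and reaching one would produce a
good configuration. Hence $k(t)$ is nondecreasing before $\sigma\wedge\zeta$,
and it changes only at jumps.

During this period, the process $\sum_{j:\,X^j_t\in S_k}q(X^j_t)$ takes values in
$[0,N\eps_k^2]$, and its drift is at least $1/2$. Its jumps are nonnegative,
because a dying particle contributes $0$ just before it jumps. Apply It\^o's
formula, stopped at a bounded time and after finitely many jumps, and then use
monotone convergence. We find that the mean length of the period is at most
$2N\eps_k^2$. Summing over $k$,
\[
\EE_\bx(\sigma\wedge\zeta)\leq t_*:=2N\sum_{k\geq0}\eps_k^2<\infty,
\qquad\forall\bx\in D^N.
\]
Together with Markov's inequality and~\eqref{eq:good}, this gives
\[
\inf_{\bx\in D^N}\PP_\bx(\zeta\leq2t_*+2)>0,
\]
and (i) follows from the Markov property.\qed

\subsection{Proof of Theorem~\ref{thm:main}(ii)}

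Let $K\subset S_0$ be a closed ball of free points, and let $g(x)$ be the
probability that Brownian motion started from $x$ hits $K$ before $\td$. The
function $g$ is positive, continuous and superharmonic in $D$. Our goal is to
find $t_1>0$ such that
\begin{equation}\label{eq:B}
\PP_x(t_1<\td)\leq Cg(x),\qquad\forall x\in D.
\end{equation}
This is the analogue of the inequality in Condition~(B) of~\cite{CV}, with $g$ in
the role of the scale function.

\medskip\noindent\textit{Step 1: a lower bound on $g$.}\\
By (P2), $g(x)\geq c_0\inf_{A_{x,k}}g$ for free $x\in S_k$, $k\geq k_0$. Starting
from such a point, we iterate this inequality until we reach a shell of index
less than $k_0$, where $g$ is bounded below on free points. A step from $S_j$
increases $|x|$ by at least $\sqrt{T_j}$. So at most
$C2^{-j}/\sqrt{T_j}\leq C2^j$ steps start from $S_j$, and only indices
$j\leq k+C$ occur. The total number of steps is at most $C2^k$.

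From a point $x$ of a collar, the probability of leaving the collar before
absorption is a radial harmonic function, and it is at least $c\sqrt{q(x)}$.
Hence there is $C_1$ such that, for all $k\geq0$ and $x\in S_k\cap D$,
\begin{equation}\label{eq:glow}
g(x)\geq e^{-C_12^k}\ \text{ if $x$ is free},\qquad
g(x)\geq e^{-C_12^k}\sqrt{q(x)}\ \text{ otherwise}.
\end{equation}

\noindent\textit{Step 2: exit times of the sublevel sets.}\\
Let $\sigma_n$ be the exit time of $U_n=\{x\in D:g(x)<2^{-n}\}$. For large $n$,
let $k_n$ be the largest $k$ with $e^{-C_12^k}\geq2^{-n/2}$, so that $2^{k_n}$ is
comparable to $n$. By~\eqref{eq:glow}, if $k\leq k_n$, then $U_n\cap S_k$
consists of points of collars at which $q<2^{-n}$. From such a point,
$\EE_x\sigma_n\leq2^{1-n}$ by~\eqref{eq:q}. From any other point of $U_n$, the path
remains in shells of index larger than $k_n$ until $\sigma_n$, and (P1) gives
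$\EE_x\sigma_n\leq T_{k_n}/c_0$. Thus $\sup_x\EE_x\sigma_n\leq Cn^{-79/20}$. By the
Markov property, for all $n\geq1$,
\[
\sup_{x\in D}\PP_x(\sigma_n>n^{-2})\leq C\exp(-cn^{39/20})\leq C4^{-n}.
\]

\noindent\textit{Step 3: proof of~\eqref{eq:B}.}\\
Let $t_1=\sum_{n\geq1}n^{-2}$. We may assume that $2^{-n-1}\leq g(x)<2^{-n}$ for
some $n\geq1$. Then $0=\sigma_{n+1}\leq\sigma_n\leq\dots\leq\sigma_1\leq\td$, and
$\PP_x(\sigma_j<\td)\leq2^jg(x)$ because $g$ is superharmonic. If $t_1<\td$, then
either $\sigma_1<\td$, or there is $j\leq n$ with $\sigma_{j+1}<\td$ and
$\sigma_j-\sigma_{j+1}>j^{-2}$. By the strong Markov property and Step~2,
\[
\PP_x(t_1<\td)\leq2g(x)+\sum_{j\geq1}2^{j+1}g(x)\,C4^{-j}\leq Cg(x).
\]

\noindent\textit{Step 4: proof of~\eqref{eq:unif}.}\\
This last step is classical~\cite{DS}. Let $p_t(x,x')$ be the transition density
of the absorbed process. Since $D$ is a bounded domain, $-\frac12\Delta$ with
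Dirichlet conditions has a simple first eigenvalue $\lambda_0$, a positive
eigenfunction $\phi$ normalized in $L^2(D)$, and a spectral gap $\gamma>0$. The
function $\phi$ is superharmonic and bounded below on $K$, so $\phi\geq cg$. As
$p_1$ is bounded, \eqref{eq:B} gives
$p_{t_1+1}(x,x')\leq C\PP_x(t_1<\td)\leq C\phi(x)$. By symmetry, with
$t_2=2t_1+1$,
\[
p_{t_2}(x,x')=\int_Dp_{t_1}(x,z)p_{t_1+1}(z,x')\,dz
\leq C\,\PP_x(t_1<\td)\,\phi(x')\leq C\phi(x)\phi(x').
\]
In particular $\|p_{t_2}(x,\cdot)\|_2\leq C\phi(x)$. The spectral theorem then
yields, for $t\geq2t_2$,
\[
|e^{\lambda_0t}p_t(x,x')-\phi(x)\phi(x')|\leq Ce^{-\gamma t}\phi(x)\phi(x').
\]
Integrating against $\mu(dx)$ and normalizing, we obtain~\eqref{eq:unif} with
$\alpha(dx)$ proportional to $\phi(x)\,dx$.\qed

\end{document}
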